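\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vi}{\varphi}
\newcommand{\om}{\omega}

\title{Coarse embeddings between lattices of equal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in a simple Lie group of real rank $r\ge2$, and let $\Lambda$ be a lattice of the same rank whose locally symmetric space contains no compact, locally irreducible, totally geodesic submanifold of rank $r$. We show that $\Gamma$ embeds coarsely into $\Lambda$ if and only if a subgroup of finite index of $\Gamma$ is isomorphic to a subgroup of $\Lambda$. No assumption on the root systems is needed. In particular, for $n\ge3$ there is no coarse embedding of $\SL(n,\Z)$ into $\Sp(2n-2,\Z)$.

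We also show that $F_2\times\Z^{n-2}$ does not embed quasi-isometrically into $\SL(n,\Z)$ for $n\ge3$. Hence $\SL(2,\Z)\times\SL(2,\Z)$ does not embed quasi-isometrically into $\SL(3,\Z)$. These results answer both parts of a question of \textsc{Fisher} and \textsc{Nguyen}.
\end{abstract}

\noindent\textbf{MS classification numbers.} 22E40 (Primary); 20F65, 37A17, 53C35

\section{Introduction}

A basic problem in the large-scale geometry of lattices is to decide which lattice can be placed inside which other one. This paper treats lattices of the same rank $r\ge2$.

A map between finitely generated groups is called \emph{regular} if it is Lipschitz for the word metrics and its fibres have bounded cardinality. Quasi-isometric embeddings, coarse embeddings and injective homomorphisms are all regular.

The quasi-isometries between non-uniform lattices of higher rank were determined by \textsc{Schwartz} \cite{Sch} and \textsc{Eskin} \cite{Esk}. The work closest to ours is that of \textsc{Fisher} and \textsc{Nguyen} \cite{FN}. They show that a quasi-isometric embedding between non-uniform lattices in simple groups of the same rank is at bounded distance from a virtual homomorphism, under two hypotheses. One excludes compact orbits of intermediate subgroups. The other requires every linear embedding between the two patterns of root hyperplanes to be conformal.

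For symmetric spaces the second hypothesis cannot be dropped. \textsc{Fisher} and \textsc{Whyte} \cite{FW} constructed quasi-isometric embeddings
\[
\SL(n,\R)/\SO(n)\to\Sp(2n-2,\R)/\mathrm U(n-1)\quad\text{and}\quad \mathbb H^2\times\mathbb H^2\to\SL(3,\R)/\SO(3)
\]
for $n\ge 3$, where no totally geodesic ones exist. Fisher and Nguyen ask (\cite{FN}, Question~1.8) whether there are also quasi-isometric embeddings
\[
\SL(n,\Z)\to\Sp(2n-2,\Z)\quad\text{and}\quad\SL(2,\Z)\times\SL(2,\Z)\to\SL(3,\Z).
\]
We show that neither exists. The first case follows from Theorem~\ref{T:main}: a regular map between lattices of equal rank forces either a virtual inclusion of groups, or a compact totally geodesic submanifold of full rank in the target. That theorem has no hypothesis on the patterns, and it applies to a much larger class of maps than quasi-isometric embeddings. The second case follows from Theorem~\ref{T:tree}.

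The first step of our proof is a loose analogue of the root analysis in \textsc{Klein}'s classification of totally geodesic submanifolds in rank two \cite{Kl}. There one first relates the roots and root spaces of a Lie triple system to those of the ambient space. In maximal rank the roots form a subset of the ambient roots (\cite{Kl}, Proposition~2.1), and Lie brackets decide which configurations can occur. Only then are the submanifolds constructed. For a regular map we proceed in three steps.
\begin{enumerate}
\item[(1)] We attach to the map a subsystem of roots and subspaces of the ambient root spaces. The resulting identification of Cartan subspaces need not be conformal. A bracket computation shows that it nevertheless preserves the coroot of the highest root.
\item[(2)] This distinguished direction yields a uniform estimate, which controls how far a certain unipotent orbit can go into the cusps of the target.
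\item[(3)] \textsc{Ratner}'s theorems turn the closure of that orbit into a totally geodesic submanifold.
\end{enumerate}
For $F_2\times\Z^{n-2}$ the last step is replaced by the theorem of \textsc{Einsiedler}, \textsc{Katok} and \textsc{Lindenstrauss} \cite{EKL} on bounded orbits of the diagonal group.

Several further ideas are borrowed. Invariant measures on spaces of coarse embeddings were used by \textsc{Shalom} \cite{Sha}. Lemma~\ref{L:track} is a several-variable form of a regularity criterion of \textsc{Kaimanovich} \cite{Kai}. The maximum principle of step~(2) is adapted from the theory of harmonic maps, see \textsc{Benoist} and \textsc{Hulin} \cite{BH} and the stability condition of \textsc{Riestenberg} and \textsc{Smillie} \cite{RS}. Ratner's theorems also enter the rigidity proofs of \cite{Esk} and \cite{FN}.

Section~\ref{S:general} collects the facts needed for both theorems. Section~\ref{S:lattices} deals with maps between lattices: the theorem is stated in Subsection~\ref{SS:statement}, steps (1)--(3) occupy Subsections~\ref{SS:roots}--\ref{SS:ratner}, and the symplectic and special linear groups are treated in Subsection~\ref{SS:sp}. Section~\ref{S:tree} deals with $F_2\times\Z^{n-2}$. Section~\ref{S:summary} lists the results in a table.

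\section{General facts on stationary families of maps}\label{S:general}

Throughout, $Y$ is a symmetric space of non-compact type and rank $r$, and $G'=N'A'K'$ is an Iwasawa decomposition of the identity component of its isometry group. The restricted roots are denoted by $\Delta'$ and the positive ones by $\Delta'_+$. We identify $Y$ with $S'=N'A'$, so that the base point is $e$. The homomorphism $h':S'\to\g a'$, $n\exp H\mapsto H$, is $1$-Lipschitz. The action of $S'$ on $N'=S'/A'$ is written $s*n$. The symbol $o(|H|)$ stands for a quantity bounded by $\eps|H|+C_\eps$ for every $\eps>0$.

For $v\in N'$, the distance $d(e,v)$ agrees with $\log(1+|\log v|)$ up to multiplicative and additive constants. Consequently, for $t\to+\infty$,
\begin{equation}\label{eq:dich}
d(\exp tH,\,v\exp tH)\quad
\begin{cases}\text{is bounded, if all roots occurring in $\log v$ are $\ge0$ at $H$,}\\ \text{grows linearly otherwise.}\end{cases}
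\end{equation}

\begin{Lemma}\label{L:track}
Let $c:\R^r\to S'$ be a map such that $d(c(H),c(H'))$ is bounded for $|H-H'|\le1$. Suppose $h'(c(H))=LH+o(|H|)$ with a linear map $L$. Then there is $u\in N'$ with
\[ d(c(H),u\exp LH)=o(|H|). \]
If $L$ is invertible, $u$ is unique. It is then the limit, for $t\to\infty$, of the $N'$-component of $c(tH)$, for any $H$ with $LH$ in the open negative chamber.
\end{Lemma}

\begin{proof}
We prove the first assertion successively in a chain of quotients of $S'$, starting with $A'$. In each step we have a quotient $\bar S$ and a normal subgroup $Z\cong\R$ which is central in the nilradical and on which $A'$ acts by a root $\lambda$. The assertion for $\bar S/Z$ gives
\[ c(H)=u\,\zeta(H)\exp(LH)\,w(H)\quad\text{with } \zeta(H)\in Z,\quad d(e,w(H))=o(|H|). \]
As $Z$ is exponentially distorted, we get $|\zeta(H)-\zeta(H')|\le e^{\lambda(LH)+o(|H|)}$ for $|H-H'|\le1$.

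If $\lambda\circ L=0$, this gives $|\zeta(H)|\le e^{o(|H|)}$, and $u$ serves for $\bar S$. Otherwise choose a unit vector $H_1$ with $\lambda(LH_1)<0$. Summing a geometric series shows that $\zeta(H+kH_1)$ converges for $k\to\infty$ to some $\zeta_\infty$ independent of $H$, and that $|\zeta(H)-\zeta_\infty|\le e^{\lambda(LH)+o(|H|)}$. Then $u\zeta_\infty$ serves for $\bar S$.

For $LH$ in the open negative chamber, conjugation by $\exp(tLH)$ contracts $N'$ exponentially. This proves the description of $u$, and hence its uniqueness.
\end{proof}

The domain of our maps will be a solvable group $S=N\rtimes A$ of one of two kinds.
\begin{itemize}
\item $S$ is the Iwasawa group of a symmetric space $X$ of non-compact type and rank $r$, identified with $X$. We use the above notation without primes.
\item $N=\Q_2$ and $A=\Z^r$. The first generator $a_0$ of $A$ acts on $N$ by multiplication by $2$, and the others act trivially. Then $S$ acts transitively on $\mathcal T\times\Z^{r-1}$, where $\mathcal T$ is the vertex set of the trivalent tree of balls in $\Q_2$. We pull the metric back to $S$.
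\end{itemize}
In both cases we write the elements of $A$ as $\exp H$ with $H\in\R^r$.

\begin{Def}
A \emph{stationary family} consists of a locally compact, second countable space $\Omega$ with a continuous right action of $S$, an invariant ergodic probability measure $\mu$, and a continuous map $\Omega\times S\to S'$, $(\om,s)\mapsto\om(s)$. This map is to be uniformly Lipschitz in $s$ and to satisfy $\om(st)=\om(s)\,(\om\cdot s)(t)$.

The \emph{linear part} of the family is the linear map $L:\R^r\to\g a'$ with $LH=\int h'(\om(\exp H))\,d\mu$.
\end{Def}

\begin{Prop}\label{P:boundary}
For every stationary family the following holds.
\begin{enumerate}
\item[(a)] $A$ acts ergodically.
\item[(b)] For $\om$ in an $A$-invariant conull Borel set $\Omega_1$ there is $u(\om)\in N'$ with
\[ d(\om(\exp H),u(\om)\exp LH)=o(|H|). \]
\item[(c)] Suppose that $L$ is invertible. For $\om$ in an $S$-invariant conull set, the condition
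\begin{equation}\label{eq:phi}
d(\om(n\exp H),\,\vi_\om(n)\exp LH)=o(|H|)
\end{equation}
defines $\vi_\om(n)\in N'$ for almost every $n\in N$. This element depends measurably on $(\om,n)$, and
\begin{equation}\label{eq:equi}
\vi_\om(s*n)=\om(s)*\vi_{\om\cdot s}(n)\qquad(s\in S).
\end{equation}
\end{enumerate}
\end{Prop}

\begin{proof}
Some element of $A$ contracts $N$. By Mautner's lemma, $A$-invariant vectors in $L^2(\mu)$ are therefore $S$-invariant. This is (a).

For fixed $\exp H\in A$, the limit of $h'(\om(\exp kH))/k$ exists almost everywhere by Birkhoff's theorem. It is $A$-invariant, because $d(a\exp kH,\exp kH)=d(a,e)$ for $a\in A$. So it equals $LH$. Using countably many directions and the Lipschitz bound, we see that the set $\Omega_1$ of all $\om$ with $h'(\om(\exp H))=LH+o(|H|)$ is conull. Lemma~\ref{L:track} now gives (b); for $A=\Z^r$ we first round $H$ to a lattice point.

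For (c), take those $\om$ for which $\om\cdot n\in\Omega_1$ for almost every $n$, and put $\vi_\om(n):=\om(n)*u(\om\cdot n)$. Measurability and \eqref{eq:equi} follow from the last part of Lemma~\ref{L:track}.
\end{proof}

We shall also need a lower bound for distances in terms of Busemann functions.

\begin{Lemma}\label{L:buse}
For every $R_0$ there is $D_0$ with the following property. Let $p_1,p_2,q_1,q_2\in Y$ satisfy $d(p_1,p_2)\ge D_0$ and $d(p_i,q_i)\le R_0$. Let $b_i$ be the Busemann function, vanishing at $p_i$, of the ray from $p_i$ through $p_{3-i}$. Then
\[ d(q_1,q_2)\ge d(p_1,p_2)+b_1(q_1)+b_2(q_2)-1. \]
\end{Lemma}

\begin{proof}
The function $\beta:=b_1+b_2+d(p_1,p_2)$ depends only on the line through $p_1$ and $p_2$, and it does so continuously. It vanishes on all parallel lines. Let $z$ be the midpoint of $q_1q_2$. As the $b_i$ are $1$-Lipschitz,
\[ d(q_1,q_2)\ge d(p_1,p_2)+b_1(q_1)+b_2(q_2)-\beta(z). \]
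Suppose $\beta(z)>1$ along a sequence with $d(p_1,p_2)\to\infty$. Move the midpoint of $p_1p_2$ to $e$. By convexity of the distance, along a subsequence the segments $p_1p_2$ and $q_1q_2$ converge to parallel lines and $z$ converges to a point of the second line. Then $\beta(z)\to0$, a contradiction.
\end{proof}

\section{Lattices of equal rank, and the groups $\Sp(2r,\Z)$ and $\SL(r+1,\Z)$}\label{S:lattices}

In this section $X$ is an irreducible symmetric space of non-compact type of the same rank $r\ge2$ as $Y$, and $G$ is the identity component of its isometry group.

\subsection{The embedding theorem}\label{SS:statement}

\begin{Theorem}\label{T:main}
Let $\Gamma\subset G$ and $\Lambda\subset G'$ be lattices, and suppose that there is a regular map $\Gamma\to\Lambda$. Then $Y$ contains an irreducible totally geodesic subspace $Y'$ of rank $r$ for which one of the following holds.
\begin{enumerate}
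\item[(i)] There are a subgroup $\Gamma_0\subset\Gamma$ of finite index, an injective homomorphism $\Gamma_0\to\Lambda$, and an equivariant homothety $X\to Y'$.
\item[(ii)] The stabilizer of $Y'$ in $\Lambda$ acts cocompactly on $Y'$, and the root system of $Y'$ contains a linear copy of that of $X$.
\end{enumerate}
In particular, if there is no $Y'$ as in (ii), the following are equivalent: $\Gamma$ has a regular map to $\Lambda$; it has a coarse embedding into $\Lambda$; it has a quasi-isometric embedding into $\Lambda$; it is virtually isomorphic to a subgroup of $\Lambda$.
\end{Theorem}

We use the theorem of \textsc{Lubotzky}, \textsc{Mozes} and \textsc{Raghunathan} \cite{LMR}: for a lattice in a simple group of rank at least $2$, the orbit map to the symmetric space is a quasi-isometric embedding. It shows that the homomorphism in (i) is a quasi-isometric embedding. So the last assertion of Theorem~\ref{T:main} follows from the first.

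\begin{Remark}
Alternative (ii) cannot be omitted. If it holds, then $Y'$, and with it every lattice in the isometry group of $Y'$, embeds quasi-isometrically into $\Lambda$. It corresponds to the hypothesis on compact orbits in \cite{FN}. For $r=2$ the candidates for $Y'$ can be read off, by duality, from the table in Section~6 of \cite{Kl}.

Theorem~\ref{T:main} decides whether a map exists. We do not claim that the given map is at bounded distance from the homomorphism in (i). That conclusion is obtained in \cite{FN} for quasi-isometric embeddings under the hypothesis on patterns.
\end{Remark}

The next four subsections contain the proof of Theorem~\ref{T:main}.

\subsection{The geometry of a regular map}

We may assume that $\Gamma$ and $\Lambda$ are torsion-free. By \cite{LMR}, the given map defines a Lipschitz map from $\Gamma e\subset X$ to $\Lambda e\subset Y$. A Lipschitz map from a subset of a metric space into a homogeneous Hadamard manifold has a Lipschitz extension to the whole space \cite{LPS}. We thus obtain a $C$-Lipschitz map $X\to Y$ which sends $\Gamma e$ into $\Lambda e$ and is at most $C$-to-one on $\Gamma e$.

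A coset $x\in G/\Gamma$ determines the uniformly discrete set $xe\subset X$. We put $D(x):=d(e,xe)$, and likewise for $G'/\Lambda$. The function $D$ is proper. Let $m$ be the invariant probability measure on $G/\Gamma$.

Let $\Omega$ be the space of triples $\om=(x,f,x')$ such that
\begin{itemize}
\item $x\in G/\Gamma$ and $x'\in G'/\Lambda$;
\item $f:X\to Y$ is $C$-Lipschitz with $f(e)=e$;
\item $f$ sends $xe$ into $x'e$ and is at most $C$-to-one on $xe$.
\end{itemize}
We use the topology of locally uniform convergence for $f$, and we put
\[ \om(s):=f(s),\qquad \om\cdot s:=\bigl(s^{-1}x,\ f(s)^{-1}f(s\,\cdot\,),\ f(s)^{-1}x'\bigr). \]
The defining conditions are closed, and $D(x')\le C\,D(x)$. Hence the projection $\Omega\to G/\Gamma$ is proper. Composing our map with isometries shows that it is onto.

The probability measures on $\Omega$ which project to $m$ therefore form a non-empty compact convex set. As $S$ is amenable, one of them is $S$-invariant. By Moore's theorem $m$ is $S$-ergodic, so almost all ergodic components again project to $m$. We call an $S$-invariant ergodic probability measure that projects to $m$ \emph{admissible}. Every admissible measure makes $\Omega$ a stationary family.

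\begin{Lemma}\label{L:collapse}
Let $\mu$ be admissible. For almost every $\om$ the following holds. Let $\alpha\in\Delta_+$, $0\ne Z\in\g g_\alpha$ and $\alpha(H)<0$. Then for almost every $n\in N$ there is no map $q:[0,\infty)\to Y$ with
\[ d\bigl(\om(n\exp(\tau Z)\exp tH),\,q(t)\bigr)=o(t)\quad\text{for almost all }\tau\in[0,1]. \]
\end{Lemma}

\begin{proof}
The function $D(\exp(-H)x)-D(x)$ is bounded. So $D(\exp(-kH)x)/k$ converges almost everywhere by Birkhoff's theorem, and the limit is $0$ by recurrence. By the Lipschitz property this holds for all $H$ simultaneously. Put $s_{\tau,t}:=n\exp(\tau Z)\exp tH$. By Fubini's theorem, for almost all $\om$ and $n$ we have $d(s_{\tau,t},xe)=o(t)$ for almost all $\tau$.

Suppose that $q$ exists, and let $\eps>0$. For large $t$, the set of $\tau$ with $d(s_{\tau,t},xe)\le\eps t$ and $d(\om(s_{\tau,t}),q(t))\le\eps t$ has measure at least $\frac12$. The corresponding points $s_{\tau,t}$ contain a $1$-separated set with at least $c_1e^{|\alpha(H)|t}$ elements, where $c_1>0$ does not depend on $t$.

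Each of these points is within $\eps t$ of a point of $xe$ whose image lies in $x'e$ and within $(C+1)\eps t$ of $q(t)$. Since volumes in $X$ and $Y$ grow at most exponentially, their number is at most $C_1e^{C_1\eps t}$, with $C_1$ independent of $\eps$. For small $\eps$ this is a contradiction.
\end{proof}

It follows that the linear part $L$ of an admissible measure is invertible. Indeed, suppose $LH=0$ with $H\ne0$. After a change of sign, some positive root is negative at $H$. Proposition~\ref{P:boundary}(b) gives $d(\om(n\exp tH),e)=o(t)$ for almost all $\om$ and $n$, contrary to the lemma.

\subsection{Roots and root spaces of a regular map}\label{SS:roots}

We fix an admissible measure $\mu$ and identify $\g a$ with $\g a'$ by $L$. Then $A$ acts diagonally on $\g g\oplus\g g'$. A subspace is called \emph{graded} if it is invariant under this action.

\begin{Lemma}\label{L:graded}
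Let $\g e_\om\subset\g g\oplus\g g'$ be a measurable family of subspaces. Suppose that for every $H$, almost every $\om$ and all integers $k\geq 1$,
\[ \g e_\om=\Ad(\exp kH,\exp H_k)\,\g e_{\om\cdot\exp kH}\quad\text{with some }H_k=kH+o(k). \]
Then almost every $\g e_\om$ is graded.
\end{Lemma}

\begin{proof}
Use Pl\"ucker coordinates for a basis of weight vectors of $\g a\times\g a'$. Consider two coordinates which do not vanish at $\g e_\om$, and let $\kappa$ be the difference of their weights for the diagonal action. Along the orbit $\om\cdot\exp kH$, the logarithm of the modulus of their ratio equals $-k\kappa(H)+o(k)$. Poincar\'e recurrence forces $\kappa(H)=0$. Letting $H$ run through a basis, we see that the Pl\"ucker vector of $\g e_\om$ is a weight vector.
\end{proof}

Let $\g n_2\subset\g n$ be the sum of the root spaces whose root is not a multiple of a simple root. It is a non-zero ideal; let $N_2$ be the corresponding group. Part (a) of the next proposition is the counterpart of \cite{Kl}, Proposition~2.1(b).

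\begin{Prop}\label{P:roots}
There are a measurable map $p:\Omega\to S'$, a graded subalgebra $\g m\subset\g n'$ and an injective $A$-equivariant homomorphism $\psi:N_2\to N'$ with the following properties. Put
\[ \Phi_\om(s):=p(\om)^{-1}\om(s)\,p(\om\cdot s),\qquad V:=\{(y,\psi(y))\mid y\in N_2\}. \]
\begin{enumerate}
\item[(a)] $\g m_\gamma\ne0$ for all $\gamma\in\Delta_+$; in particular $\Delta_+\subset\Delta'_+$. If $\g m_\lambda\ne0$ and $\lambda$ is not a multiple of a simple root of $X$, then $\lambda\in\Delta_+$.
\item[(b)] For each $a\in A$ and $y\in N_2$ we have $\Phi_\om(a)=a$ and $\Phi_\om(y)=\psi(y)$ for almost every $\om$.
\item[(c)] For almost all $\om$ and $n$, the element $\Phi_\om(n)$ lies in $N'$, the pair $(n,\Phi_\om(n))$ normalizes $V$, and
\[ d(\om(n\exp H),\,p(\om)\Phi_\om(n)\exp H)=o(|H|). \]
\item[(d)] For almost every $\om$ and every $y\in N_2$ we have $\Phi_\om(yn)=\psi(y)\Phi_\om(n)$ for almost every $n$.
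\item[(e)] For almost every $\om$, any closed connected subgroup of $N'$ which contains almost all $\Phi_\om(n)$ contains $\exp\g m$.
\end{enumerate}
\end{Prop}

\begin{proof}
\textbf{Increments of the boundary map.} Fix $\om$ and put $\xi(n,g):=\vi_\om(n)^{-1}\vi_\om(ng)$ for $n,g\in N$. Identities for $\xi$ are meant for each fixed $g$ and almost every $n$.

For a closed convex cone $\mathcal C\subset\g a^*$, let $N_{\mathcal C}$ and $N'_{\mathcal C}$ be the subgroups formed from the positive roots in $\mathcal C$. Let $g\in N_{\mathcal C}$, and let $H$ belong to the dual cone. Then $n\exp tH$ and $ng\exp tH$ stay at bounded distance. By \eqref{eq:phi} and \eqref{eq:dich}, all roots occurring in $\log\xi(n,g)$ are non-negative at $H$. Thus
\begin{equation}\label{eq:cone}
g\in N_{\mathcal C}\ \Longrightarrow\ \xi(n,g)\in N'_{\mathcal C}.
\end{equation}

By a \emph{ray} we mean the cone spanned by one positive root of $X$. It is \emph{simple} if it contains a simple root. Let $\rho\ne\sigma$ be rays, let $\mathcal C$ be the cone they span, and let $v\in N_\rho$, $w\in N_\sigma$. The element $w_1:=v^{-1}wv$ involves only roots in $\mathcal C\setminus\rho$. From $wv=vw_1$ we get
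\[ \xi(n,w)\,\xi(nw,v)=\xi(n,v)\,\xi(nv,w_1). \]
We apply the homomorphic retraction $N'_{\mathcal C}\to N'_\rho$. By \eqref{eq:cone} it kills $\xi(n,w)$ and $\xi(nv,w_1)$, and so
\begin{equation}\label{eq:indep}
\xi(nw,v)=\xi(n,v).
\end{equation}

If $\rho$ is simple, \eqref{eq:indep} shows that $\xi(n,v)$ depends only on $v$ and on the image $n_\rho$ of $n$ under the retraction $N\to N_\rho$. If $\rho$ is not simple, the groups $N_\sigma$ with $\sigma\ne\rho$ generate $N$, so $\xi(\,\cdot\,,v)$ is constant. The elements $g$ for which $\xi(\,\cdot\,,g)$ is constant form a group. Hence there is a measurable, and therefore continuous, homomorphism $\psi_\om:N_2\to N'$ with
\begin{equation}\label{eq:psi}
\vi_\om(ny)=\vi_\om(n)\,\psi_\om(y)\qquad(y\in N_2).
\end{equation}
Let $V_\om$ be its graph.

Let $\rho$ be simple, $v\in N_\rho$ and $y\in N_2$. Evaluating $\xi(n,\cdot\,)$ on $vy=(vyv^{-1})v$ gives $\xi(n,v)\psi_\om(y)=\psi_\om(vyv^{-1})\xi(n,v)$. As such elements $v$ generate $N$,
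\begin{equation}\label{eq:norm}
(g,\xi(n,g))\text{ normalizes }V_\om\qquad(g\in N).
\end{equation}

\textbf{The algebra of increments.} For a simple ray $\rho$, let $\g d_\rho\subset\g n_\rho\oplus\g n'_\rho$ be the subalgebra generated by the logarithms of the essential values of $(n,v)\mapsto(v,\xi(n,v))$ on $N\times N_\rho$.

Let $\sigma\ne\rho$ be another simple ray, $v\in N_\rho$ and $w\in N_\sigma$. Then $vw=wvy$ with $y\in N_2$, and by \eqref{eq:indep}
\[ \xi(n,v)\,\xi(n,w)=\xi(n,w)\,\xi(n,v)\,\psi_\om(y). \]
The variables $n_\rho$ and $n_\sigma$ are independent. So every essential value for $\rho$ commutes modulo $V_\om$ with every essential value for $\sigma$. In simply connected nilpotent groups, centralizers and normalizers of connected subgroups are connected. Together with \eqref{eq:norm}, this shows that
\[ \g d_\om:=\operatorname{Lie}(V_\om)\oplus\bigoplus_{\rho\text{ simple}}\g d_\rho \]
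is a subalgebra of $\g n\oplus\g n'$. It projects onto $\g n$. By \eqref{eq:cone}, $\operatorname{Lie}(V_\om)$ is the part of $\g d_\om$ that belongs to the non-simple rays.

The algebra $\g d_\om$ depends measurably on $\om$, and \eqref{eq:equi} gives
\begin{equation}\label{eq:d}
\g d_\om=\Ad\bigl(\exp h(s),\exp h'(\om(s))\bigr)\,\g d_{\om\cdot s}\qquad(s\in S).
\end{equation}
By Lemma~\ref{L:graded}, almost every $\g d_\om$ is graded. In particular $\psi_\om$ is $A$-equivariant.

If $\psi_\om$ had a kernel, the kernel would contain $\exp\R Z$ for a root vector $Z$. Then $\vi_\om(n\exp\tau Z)=\vi_\om(n)$ for almost all $(n,\tau)$, contrary to Lemma~\ref{L:collapse}. So $\psi_\om$ is injective.

The graded ideal $\g d_\om\cap(\g n\oplus0)$ of $\g n$ therefore meets $\g n_2$ trivially. A non-zero root vector on a simple ray has a non-zero bracket with the root space of an adjacent simple root, and this bracket lies in $\g n_2$. Since $X$ is irreducible and $r\ge2$, the ideal is zero. Consequently
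\[ \g d_\om=\{(\pi_\om Z,Z)\mid Z\in\g m_\om\} \]
for a graded subalgebra $\g m_\om\subset\g n'$ and a graded surjection $\pi_\om:\g m_\om\to\g n$. This surjection is injective on each weight space whose weight does not lie on a simple ray. So $\g m_\om$ satisfies (a).

\textbf{Normalization.} As $\g d_\om$ is graded, \eqref{eq:d} says that
\[ \g m_{\om\cdot s}=\g m_\om\quad\text{and}\quad\pi_{\om\cdot s}=\pi_\om\circ\Ad\exp\bigl(h'(\om(s))-h(s)\bigr). \]
By ergodicity $\g m_\om$ is a constant $\g m$. Define $H_\om\in\g a$ by $\alpha(H_\om)=-\log\|\pi_\om|_{\g m_\alpha}\|$ for all simple roots $\alpha$ of $X$. Then
\[ h'(\om(s))+H_{\om\cdot s}=h(s)+H_\om. \]
It follows that $\psi:=\exp(-H_\om)\,\psi_\om\,\exp(H_\om)$ is invariant under $S$, hence constant. Put $p(\om):=u(\om)\exp H_\om$. By \eqref{eq:equi},
\[ \Phi_\om(n\exp H)=\exp(-H_\om)\,u(\om)^{-1}\vi_\om(n)\,\exp(H_\om+H). \]

By \eqref{eq:equi}, statements \eqref{eq:psi} and \eqref{eq:norm} for $\om$ at $n$ are equivalent to the same statements for $\om\cdot n$ at $e$. As $\mu$ is $N$-invariant, they hold at $n=e$ for almost every $\om$. This gives (b) and (c).

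By \eqref{eq:psi} and Fubini's theorem, we may change $\Phi_\om$ on a null set of $N$ so that $\Phi_\om(ny)=\Phi_\om(n)\psi(y)$ holds identically. Then (c) yields $\Phi_\om(yn)=\Phi_\om(n)\psi(n^{-1}yn)=\psi(y)\Phi_\om(n)$, which is (d).

Finally, a subgroup as in (e) contains almost all the elements $\exp(-H_\om)\xi(n,g)\exp(H_\om)$, for each $g$. Its Lie algebra therefore contains $\Ad\exp(-H_\om)\,\g m=\g m$.
\end{proof}

A root $\delta\in\Delta$ now has two coroots: $\delta^\vee$ as a root of $X$, and $\delta^{\vee\prime}$ as a root of $Y$. They may differ, as they do for the embeddings of \cite{FW}. For the highest root they agree.

\begin{Prop}\label{P:coroot}
The highest root $\theta$ of $X$ satisfies $\theta^{\vee\prime}=\theta^\vee$.
\end{Prop}

\begin{proof}
Let $\gamma,\delta\in\Delta_+$ be non-proportional. We claim that
\begin{equation}\label{eq:string}
q:=-\gamma(\delta^{\vee\prime})>0\ \Longrightarrow\ \gamma+q\delta\in\Delta_+.
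\end{equation}
A non-zero $Z\in\g m_\delta$ belongs to an $\g{sl}_2$-triple of $\g g'$ with semisimple element $\delta^{\vee\prime}$. Hence $(\ad Z)^q$ is injective on $\g g'_\gamma$. So $\g m_{\gamma+q\delta}\ne0$, and Proposition~\ref{P:roots}(a) gives \eqref{eq:string}.

The span of the roots not orthogonal to $\theta$ in $\Delta$ is invariant under the Weyl group, so it is $\g a^*$. Apart from $\pm\theta$, these roots are the $\pm\gamma$ with $\gamma\in\Delta_+$ and $\gamma(\theta^\vee)=1$. It suffices to prove $\gamma(\theta^{\vee\prime})=1$ for such $\gamma$.

Put $\delta:=\theta-\gamma\in\Delta_+$. The case $\gamma=\delta$ is clear. Otherwise $\gamma,\delta,\theta$ are pairwise non-proportional. If $\delta(\theta^{\vee\prime})<0$, then \eqref{eq:string} produces a root of $X$ higher than $\theta$. If $\delta(\theta^{\vee\prime})=0$, then $\theta(\delta^{\vee\prime})=0$ and $\gamma(\delta^{\vee\prime})=-2$, and \eqref{eq:string} produces the root $\gamma+2\delta=\theta+\delta$. Both are impossible. So $\delta(\theta^{\vee\prime})\ge1$, and by symmetry $\gamma(\theta^{\vee\prime})\ge1$. These two integers have sum $2$.
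\end{proof}

\subsection{A uniform estimate}

So far the map $p$ is only measurable, and we know nothing about the position of $\psi(N_2)$ relative to the cusps of $\Lambda$. To obtain this information we consider all admissible measures at once.

Let $\varpi\ne0$ be a dominant linear form on $\g a'$. For any admissible measure, $\varpi$ has non-negative inner product, in the metric of $Y$, with all simple roots of $X$, and positive inner product with at least one. All coefficients of $\theta$ are positive, so Proposition~\ref{P:coroot} gives $\varpi(L\theta^\vee)>0$. By Proposition~\ref{P:roots}(a), only finitely many linear parts $L$ occur. We can therefore fix $H_0$ in the open positive chamber of $\g a$, close to $\theta^\vee$, and $c>0$ such that
\begin{equation}\label{eq:pos}
\varpi(LH_0)\ge2c\quad\text{for all these $L$ and all dominant $\varpi$ of norm $1$.}
\end{equation}
Put $a_t:=\exp(-tH_0)$, and fix a compact ball $B\subset N$ with normalized Haar measure $dn$.

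\begin{Lemma}\label{L:drift}
Let $R>0$. For all sufficiently large $T$, all $\om=(x,f,x')\in\Omega$ with $D(x)\le R$, and all Busemann functions $b$ of $Y$ with $b(e)=0$, we have
\[ \int_Bb(\om(na_T))\,dn\ge cT. \]
\end{Lemma}

\begin{proof}
The group $K'$ acts on $\Omega$ by $(x,f,x')\mapsto(x,kf,kx')$. So it suffices to treat the functions $b=-\varpi\circ h'$ with $\varpi$ dominant of norm $1$. Suppose that the inequality fails for $\om_j$, $\varpi_j\to\varpi$ and $T_j\to\infty$. Let $\mu_j$ be the distribution of $\om_j\cdot na_t$, with $(n,t)$ uniform in $B\times[0,T_j]$.

Expanding horospherical pieces equidistribute: for $t\to\infty$, the image of $dn$ under $n\mapsto\exp(tH_0)n^{-1}x$ tends to $m$, uniformly for $x$ in compact sets (\cite{KM}, Section~2). Since $\Omega\to G/\Gamma$ is proper, a subsequence of $\mu_j$ converges to a probability measure $\mu_\infty$ which projects to $m$. It is invariant under the $a_t$. It is also $N$-invariant, because $na_tg=n(a_tga_t^{-1})a_t$ and $a_tga_t^{-1}\to e$ for $g\in N$.

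The function $\kappa(\om):=h'(\om(a_1))$ is bounded and continuous, and
\[ \int_0^T\kappa(\om\cdot na_t)\,dt=h'(\om(na_T))+O(1). \]
Hence $\varpi(\int\kappa\,d\mu_\infty)\ge-c$.

For $a\in A$ and $\kappa_a(\om):=h'(\om(a))$ we have $\kappa(\om\cdot a)-\kappa(\om)=\kappa_a(\om\cdot a_1)-\kappa_a(\om)$. So $\kappa$ has the same integral for all $A$-translates of $\mu_\infty$. The closed convex hull of these translates contains an $S$-invariant measure. Its ergodic components are admissible, and for each of them the integral of $\kappa$ is $-LH_0$. Now \eqref{eq:pos} gives $\varpi(\int\kappa\,d\mu_\infty)\le-2c$, a contradiction.
\end{proof}

We return to the fixed admissible measure $\mu$.

\begin{Prop}\label{P:thick}
There are a Borel set $\mathcal G\subset G/\Gamma$ with $m(\mathcal G)>0$ and a compact set $\mathcal K\subset G'/\Lambda$ with the following property. For almost every $\om=(x,f,x')$ with $x\in\mathcal G$, and every $y\in N_2$ with $y^{-1}x\in\mathcal G$, we have
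\[ \psi(y)^{-1}p(\om)^{-1}x'\in p(\om)^{-1}\mathcal K. \]
\end{Prop}

\begin{proof}
\textbf{A random walk.} Choose $\ell\ge c$ with $C\,d(e,na_T)\le\ell T$ for $n\in B$ and $T\ge1$. Put $\eta:=c/(12\ell)$, and choose $R$ with $m(D>R)\le\eta/100$. Then fix $T\ge\max(1,1/c)$ as in Lemma~\ref{L:drift}, and let $D_0$ be given by Lemma~\ref{L:buse} for $R_0=\ell T$.

Let $n_1,n_2,\dots$ be independent and uniform in $B$. Put $s_0:=e$ and $s_k:=n_1a_T\cdots n_ka_T$. As conjugation by $a_T$ contracts $N$, the product
\[ n_\infty:=n_1\,(a_Tn_2a_T^{-1})\,(a_{2T}n_3a_{2T}^{-1})\cdots \]
converges. Its distribution is absolutely continuous, and $d(s_k,n_\infty a_{kT})$ is bounded.

Call the walk \emph{good for $x$} if, for every $k\ge1$, at most $\eta k$ of the indices $0\le i<k$ satisfy $D(s_i^{-1}x)>R$. If $x$ has distribution $m$, the sequence $s_i^{-1}x$ is stationary. By the maximal ergodic inequality the walk is then good with probability at least $99/100$. Let $\mathcal G$ be the set of those $x$ for which it is good with probability at least $9/10$. Then $m(\mathcal G)\ge9/10$, and $D\le R$ on $\mathcal G$.

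\textbf{Comparison of two maps.} Let $\om$ and $y$ be as in the statement. Put $\chi:=p(\om)\psi(y)p(\om)^{-1}$ and
\[ d_k:=d\bigl(\om(s_k),\ \chi^{-1}\om(ys_k)\bigr). \]
By Proposition~\ref{P:roots}(c) and (d), both points are almost surely within $o(k)$ of $p(\om)\Phi_\om(n_\infty)a_{kT}$. Hence $d_k=o(k)$ almost surely.

We always have $|d_{k+1}-d_k|\le2\ell T$. Suppose that $d_k\ge D_0$, $D(s_k^{-1}x)\le R$ and $D(s_k^{-1}y^{-1}x)\le R$. We apply Lemma~\ref{L:buse}, and then Lemma~\ref{L:drift} to $\om\cdot s_k$ and $\om\cdot ys_k$. This gives
\[ \mathbb E[d_{k+1}-d_k\mid n_1,\dots,n_k]\ge2cT-1\ge cT. \]

The martingale $W_k:=\sum_{i<k}(d_{i+1}-\mathbb E[d_{i+1}\mid n_1,\dots,n_i])$ has increments bounded by $4\ell T$. By Azuma's inequality there is $M$, depending only on $c,\ell,T$, such that with probability at least $9/10$ we have $W_k\ge-M-cTk/4$ for all $k$. With probability at least $7/10$, in addition, the walk is good for $x$ and for $y^{-1}x$. In that event, as long as $d_i\ge D_0$ for all $i<k$,
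\[ d_k\ \ge\ d_0+cTk-3\ell T\cdot2\eta k+W_k\ \ge\ d_0-M+cTk/4. \]
If $d_0\ge D_0+M$, this holds for all $k$ by induction, contrary to $d_k=o(k)$.

Therefore $d(\chi,\om(y))=d_0<D_0+M$. Since $D(y^{-1}x)\le R$, the point $\om(y)$ is within $CR$ of $x'e$. So $\chi^{-1}x'$ lies in $\mathcal K:=\{D\le D_0+M+CR\}$, which is the assertion.
\end{proof}

\subsection{The totally geodesic submanifold}\label{SS:ratner}

Define $J:\Omega\to G/\Gamma\times G'/\Lambda$ by $J(\om):=(x,p(\om)^{-1}x')$. Then
\begin{equation}\label{eq:J}
J(\om\cdot s)=(s,\Phi_\om(s))^{-1}J(\om).
\end{equation}
By Proposition~\ref{P:roots}(b), the measure $\nu:=J_*\mu$ is invariant under the diagonal action of $A$ and under the connected unipotent group $V$.

We use Ratner's theorems \cite{R1,R2} in the following form. The closure of every orbit $Vz$ is the orbit of a closed connected subgroup $Q_z\supset V$ of $G\times G'$, and it carries a $Q_z$-invariant probability measure $\nu_z$. Every $V$-ergodic invariant probability measure is of this form. In particular, $\nu_z$ is the $V$-ergodic component of $\nu$ at $z$ for almost every $z$. If $g$ normalizes $V$, then $Q_{gz}=gQ_zg^{-1}$.

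By \eqref{eq:J} and Lemma~\ref{L:graded}, the Lie algebra of $Q_{J(\om)}$ is graded. It is then an $A$-invariant function of $\om$. By Proposition~\ref{P:boundary}(a), $Q_{J(\om)}$ equals a fixed group $Q$ almost everywhere. From \eqref{eq:J} and Proposition~\ref{P:roots}(c) we now get that
\begin{equation}\label{eq:normQ}
(n,\Phi_\om(n))\text{ normalizes $Q$ for almost all $\om$ and $n$.}
\end{equation}
The measure $m$ is $N_2$-ergodic by Moore's theorem. So almost every $\nu_z$ projects to $m$, and the Lie algebra $\g q$ of $Q$ projects onto $\g g$.

\textbf{The structure of $\g q$.} Measure volumes of $Q$-orbits with a fixed Haar measure on $Q$. For $a\in A$, the volumes of $Qaz$ and $Qz$ differ by the factor $\det\Ad(a)|_{\g q}$. As $\nu$ is $A$-invariant, this factor is $1$. So the weights of $\g q$, counted with multiplicity, have sum zero. Derivations of semisimple algebras have trace zero, so the same holds for the radical $\g r$ of $\g q$.

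The radical lies in $\g g'$, and $\g a'+\g r$ is solvable. By Lie's theorem, the weight spaces of $\g r$ with non-zero weight generate a unipotent subalgebra. By Borel's fixed point theorem it lies in a minimal parabolic subalgebra containing $\g a'$. Its weights thus lie in a positive system and have sum zero, so there are none. Hence $\g r$ has weight zero. Being an ideal, it commutes with every $\g q_\lambda$, $\lambda\ne0$.

Let $\g l$ be the subalgebra generated by these spaces $\g q_\lambda$. It is an ideal of $\g q$, and its radical is central and of weight zero. Compact simple ideals also have weight zero. As $\g l$ is generated by vectors of non-zero weight, it is semisimple without compact ideals. It contains $\operatorname{Lie}(V)$, and so it projects onto the simple algebra $\g g$. One of its simple ideals is therefore the graph of a homomorphism $\Psi:\g g\to\g g'$. We obtain a direct sum of ideals
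\[ \g q=\operatorname{graph}(\Psi)\oplus\g q',\qquad\g q':=\g q\cap\g g'. \]

By the theorem of Karpelevich and Mostow, a semisimple subalgebra of $\g g'$ is stable under a Cartan involution. If the subalgebra is simple of real rank $r$, it thus defines an irreducible totally geodesic subspace $Y'\subset Y$ of rank $r$. Its centralizer in $G'$ is then compact and fixes $Y'$ pointwise.

\textbf{The case $\Psi\ne0$.} Let $Y'$ be the subspace defined by $\Psi(\g g)$. The algebra $\g q'$ centralizes $\Psi(\g g)$. So $Q$ is the product of a simple group with finite centre, whose Lie algebra is $\operatorname{graph}(\Psi)$, and a compact group. Both projections $Q\to G$ and $Q\to G'$ are proper, and $\Psi$ induces a $Q$-equivariant homothety $X\to Y'$.

For typical $z=(g\Gamma,g'\Lambda)$, the group $\Theta:=Q\cap(g\Gamma g^{-1}\times g'\Lambda g'^{-1})$ is a torsion-free lattice in $Q$. Both projections are therefore injective on $\Theta$. The image of $\Theta$ in $G$ is a lattice contained in $g\Gamma g^{-1}$, so it has finite index there. After translating by $g^{-1}$ and $g'^{-1}$ we obtain alternative (i).

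\textbf{The case $\Psi=0$.} Now $Q=G\times Q'$ and $\g l=\g g\oplus\g l'$. We have $\g l'\ne0$, because $\psi$ is injective. By \eqref{eq:normQ} and Proposition~\ref{P:roots}(e), $\g m$ normalizes $\g q'$. It then also normalizes the perfect ideal $\g l'$.

The normalizer of $\g l'$ in $\g g'$ is reductive, and it contains $\g a'$ and $\g m$. Its restricted root system therefore contains $\Delta$. If $\alpha,\beta$ are adjacent simple roots of $X$, then $\alpha+\beta$ is a root, so $\alpha$ and $\beta$ belong to the same simple ideal of the normalizer. Hence one simple ideal has real rank $r$, and all others are compact. That ideal must be $\g l'$. Let $Y'$ be the corresponding subspace. Its root system contains $\Delta$, and $Q'$ preserves $Y'$ and acts transitively on it.

Choose a typical $\om$ with $x\in\mathcal G$, and write $z=J(\om)=(x,z')$. The measure $\nu_z$ is the product of $m$ and the invariant measure on the closed orbit $Q'z'$. Fix a countable base of the topology of $G'/\Lambda$. Since $z$ is typical for its ergodic component $\nu_z$, the orbit $Vz$ meets $\mathcal G\times O$ for every basic open set $O$ that meets $Q'z'$. By Proposition~\ref{P:thick}, every such $O$ meets $p(\om)^{-1}\mathcal K$. So $Q'z'\subset p(\om)^{-1}\mathcal K$, and $Q'z'$ is compact.

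Writing $z'=g'\Lambda$, we conclude that $Q'\cap g'\Lambda g'^{-1}$ acts cocompactly on $Y'$. Thus $g'^{-1}Y'$ satisfies alternative (ii). This proves Theorem~\ref{T:main}.\qed

\subsection{Maps into $\Sp(2r,\Z)$ and $\SL(r+1,\Z)$}\label{SS:sp}

\begin{Theorem}\label{T:sp}
Let $r\ge2$, let $\Lambda$ be $\Sp(2r,\Z)$ or $\SL(r+1,\Z)$, and let $\Gamma\subset G$ be a lattice. There is a regular map $\Gamma\to\Lambda$ if and only if $\Gamma$ and $\Lambda$ have isomorphic subgroups of finite index, and in that case $\g g\cong\g g'$. In particular, for $n\ge3$ there is no regular map $\SL(n,\Z)\to\Sp(2n-2,\Z)$.
\end{Theorem}

\begin{proof}
We may divide by the finite centres. Let $Y'\subset Y$ be irreducible and totally geodesic of rank $r$. We may assume that its Lie triple system contains $\g a'$. As $\g g'$ is split, its roots form a closed irreducible subsystem of rank $r$ in $\Delta'$. By \cite{BdS}, $A_r$ has no proper closed subsystem of rank $r$, and those of $C_r$ are reducible. So $Y'=Y$.

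Since $\Lambda$ is not cocompact, alternative (ii) of Theorem~\ref{T:main} is impossible. In alternative (i), $X$ is homothetic to $Y$. The image of $\Gamma_0$ has finite covolume in $Y$, hence finite index in $\Lambda$. The converse is clear. The last assertion follows from $\g{sl}(n,\R)\not\cong\g{sp}(2n-2,\R)$.
\end{proof}

\section{The groups $F_2\times\Z^{n-2}$ and $\SL(2,\Z)\times\SL(2,\Z)$}\label{S:tree}

\subsection{The non-embedding theorem}

\begin{Theorem}\label{T:tree}
Let $n\ge3$, and let $F_2$ be the free group of rank two. There is no quasi-isometric embedding of $F_2\times\Z^{n-2}$ into $\SL(n,\Z)$. Consequently there is none of $\SL(2,\Z)^{n-1}$ into $\SL(n,\Z)$.
\end{Theorem}

\begin{Remark}
\textsc{Bensaid} and \textsc{Nguyen} \cite{BN}, extending \cite{FW}, show that a product of $r$ hyperbolic planes embeds quasi-isometrically into every symmetric space of non-compact type and rank $r$. So both groups of the theorem embed quasi-isometrically into every cocompact lattice of $\SL(n,\R)$. Unlike Theorem~\ref{T:main}, Theorem~\ref{T:tree} is proved only for quasi-isometric embeddings.
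\end{Remark}

The second assertion follows from the first, because $\SL(2,\Z)^{n-1}$ contains $F_2\times\Z^{n-2}$ as an undistorted subgroup. For the first we put $r:=n-1$, $Y:=\SL(n,\R)/\SO(n)$ and $\Lambda:=\mathrm{PSL}(n,\Z)$, so that $G'/\Lambda=\SL(n,\R)/\SL(n,\Z)$. We need two known results.
\begin{itemize}
\item The image of a quasi-isometric embedding $\R^r\to Y$ lies in the $D_1$-neighbourhood of a finite union of maximal flats. Here $D_1$ depends only on $Y$ and the constants of the embedding (\cite{EF}, \cite{KL}).
\item The set of points of $\SL(n,\R)/\SL(n,\Z)$, $n\ge3$, whose orbit under the positive diagonal group $A'$ is bounded has Hausdorff dimension $n-1$ (\cite{EKL}, Section~10).
\end{itemize}

\subsection{Bounded flats in $\SL(n,\R)/\SL(n,\Z)$}

\begin{proof}[Proof of Theorem~\ref{T:tree}]
Suppose that an embedding exists. By \cite{LMR} it gives a quasi-isometric embedding $\mathcal T\times\Z^{r-1}\to Y$ with image in $\Lambda e$, say with both constants equal to $C$.

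Let $\Omega$ be the compact space of pairs $\om=(f,x')$, where $x'\in G'/\Lambda$ and $f$ is a quasi-isometric embedding with these constants, which has image in $x'e$ and sends the base vertex to $e$. The group $S=\Q_2\rtimes\Z^r$ acts on $\Omega$ as in Section~\ref{S:lattices}. An invariant ergodic measure makes $\Omega$ a stationary family. By Proposition~\ref{P:boundary}(b), $|LH|=\lim d(e,\om(\exp kH))/k$ for $H\in\Z^r$. This is bounded below by a positive multiple of $|H|$, so $L$ is invertible.

\textbf{The limit flats are bounded.} Put $\delta(\om):=d(e,u(\om)A')$. Choose $H\in\Z^r$ with $LH$ in the open positive chamber. For $\om\in\Omega_1$, the points $\om(\exp kH)$ converge to the regular boundary point defined by $LH$. The maximal flats which contain this point at infinity are the flats $vA'$ with $v\in N'$. The distance from $\om(\exp kH)$ to any other maximal flat tends to infinity.

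We apply the first of the two quoted results to $\om|_A$. For large $k$, the point $\om(\exp kH)$ is within $D_1$ of a point $v_k\exp H_k$, where $v_k$ belongs to a finite subset of $N'$. Applying $h'$ gives $H_k=kLH+o(k)$. Hence $d(v_k\exp H_k,u(\om)\exp H_k)\to0$, and
\[ \limsup_{k\to\infty}\delta(\om\cdot\exp kH)\le D_1. \]
By recurrence, $\delta\le D_1$ almost everywhere. As $A$ is countable, $\om(A)$ lies in the $D_1$-neighbourhood of $u(\om)A'$ for almost every $\om$.

A quasi-isometric embedding $\Z^r\to\R^r$ is coarsely onto. So $u(\om)A'$ in turn lies in a bounded neighbourhood of $\om(A)\subset x'e$. In other words, $A'u(\om)^{-1}x'$ is bounded in $G'/\Lambda$. Applying this to the translates $\om\cdot w$, we find one $\om$ such that $A'\vi_\om(w)^{-1}x'$ is bounded for almost every $w\in\Q_2$.

\textbf{There are too many of them.} Write $a_0=\exp H_*$, and put $a':=\exp LH_*$. By \eqref{eq:phi} there are a set $E\subset\Z_2$ of positive measure and an integer $k_0$ such that $\vi_\om(E)$ is bounded, the above orbits are bounded for $w\in E$, and
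\[ d\bigl(\om(wa_0^k),\,\vi_\om(w)a'^k\bigr)\le\frac{k}{4C}\qquad(w\in E,\ k\ge k_0). \]
Let $w,w'\in E$ be incongruent modulo $2^j$, and put $k:=2j$. Then $d(wa_0^k,w'a_0^k)\ge k$. For large $j$ it follows that
\[ d\bigl(\vi_\om(w)a'^k,\,\vi_\om(w')a'^k\bigr)\ge\frac{k}{2C}-C\ge1. \]
Hence $|\log(\vi_\om(w)^{-1}\vi_\om(w'))|\ge e^{-C_2j}$ with a constant $C_2$. So $\vi_\om|_E$ is injective with H\"older continuous inverse. Since $E$ has Hausdorff dimension $1$ in the $2$-adic metric, $\vi_\om(E)$ has positive Hausdorff dimension.

The map $A'\times N'\to G'/\Lambda$, $(a,v)\mapsto av^{-1}x'$, is an immersion. The image of $A'\times\vi_\om(E)$ therefore has Hausdorff dimension greater than $r=n-1$. It consists of points with bounded $A'$-orbit, which contradicts \cite{EKL}.
\end{proof}

\section{Summary}\label{S:summary}

In the following table $r\ge2$, and $\Gamma$ is any lattice in a connected, centre-free, simple Lie group of real rank $r$. In the first row, $\Lambda$ is a lattice of rank $r$ for which no irreducible totally geodesic subspace of rank $r$ has a cocompact stabilizer.

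\begin{center}\small
\begin{tabular}{|c|c|c|l|c|}
\hline
domain & target & kind of map & exists & Theorem\\
\hline
$\Gamma$ & $\Lambda$ & regular & iff $\Gamma$ is virtually a subgroup & \ref{T:main}\\
$\Gamma$ & $\Sp(2r,\Z)$ & regular & iff abstractly commensurable & \ref{T:sp}\\
$\Gamma$ & $\SL(r+1,\Z)$ & regular & iff abstractly commensurable & \ref{T:sp}\\
$\SL(r+1,\Z)$ & $\Sp(2r,\Z)$ & regular & never & \ref{T:sp}\\
\hline
$F_2\times\Z^{r-1}$ & $\SL(r+1,\Z)$ & quasi-isometric & never & \ref{T:tree}\\
$\SL(2,\Z)^r$ & $\SL(r+1,\Z)$ & quasi-isometric & never & \ref{T:tree}\\
\hline
\end{tabular}
\end{center}

\end{document}
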